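\documentclass[a4paper,oneside]{amsart}
\usepackage{amssymb,amsmath}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\len}{len}
\DeclareMathOperator{\loc}{loc}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\coker}{coker}
\newcommand{\Sel}{\mathrm{Sel}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\Tam}{\mathrm{Tam}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cE}{\mathcal{E}}
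\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}

\begin{document}

\title{Selmer groups and modular symbols at an arbitrary prime}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every elliptic curve over $\bQ$ and every prime $p$, we express the corank
of the $p^\infty$-Selmer group as an order of vanishing of explicit sums of
modular symbols. For a curve without complex multiplication, these sums
determine the whole group if $p\geq 13$, if $p$ is odd and $E[p]$ is
irreducible, or if $p=2$ and the $2$-adic representation is surjective. In the
remaining cases they determine it up to a specified finite group. We assume
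neither the Iwasawa main conjecture nor the non-vanishing of Kurihara numbers,
and the reduction type and the Tamagawa numbers are arbitrary.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}

Kurihara discovered that modular symbols can describe the group structure of the
Selmer group of an elliptic curve, and not only its order. The known theorems of
this kind need an odd prime, a large Galois image, and at least a part of the
Iwasawa main conjecture. The purpose of this paper is to see what holds without
these assumptions.

We begin with notation. Let $E/\bQ$ be an elliptic curve with conductor $N$,
newform $f_E=\sum a_nq^n$, N\'eron differential $\omega$ and real period
$\Omega=\int_{E(\mathbb R)}|\omega|$. Let $p$ be any prime. We write
$\Sel:=\Sel(\bQ,E[p^\infty])$ and denote its corank by $r$. The modular symbols
\[
[x]:=\Omega^{-1}\,\mathrm{Re}\Big(2\pi\sqrt{-1}\int_{\sqrt{-1}\infty}^{x}
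f_E(z)\,\mathrm dz\Big)\qquad(x\in\bQ)
\]
are rational numbers with bounded denominators. Put
\[
\cP_m:=\{\ell\nmid Np \text{ prime}\mid
\ell-1\equiv\#E(\bF_\ell)\equiv0\pmod{p^m}\},
\]
and let $\cN_m$ be the set of square-free products of primes in $\cP_m$. Let
$k_\ell$ be the largest $k$ with $E[p^k]\subset E(\bF_\ell)$. For $d\in\cN_m$,
let $\nu(d)$ be the number of prime factors of $d$ and put
$k(d):=\sum_{\ell\mid d}k_\ell$. Fix a discrete logarithm
$\log_\ell\colon(\bZ/\ell)^\times\to\{0,\dots,\ell-2\}$ for each $\ell$. The
Kurihara number at $d$ is
\[
\widetilde\delta_d:=\sum_{a\in(\bZ/d)^\times}[a/d]\prod_{\ell\mid d}\log_\ell(a).
\]

In \cite{Kur14}, Kurihara considers odd primes $p$ such that
\begin{itemize}
\item[(a)] $E$ has good ordinary reduction at $p$,
\item[(b)] the mod $p$ Galois representation is surjective,
\item[(c)] $p$ divides neither $\#E(\bF_p)$ nor the product $\Tam(E)$ of the
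Tamagawa numbers,
\end{itemize}
and integers $d\in\cN_1$ with $k(d)=0$. His first conjecture is that some
$\widetilde\delta_d$ is a $p$-adic unit. His second is that, if $d$ is minimal
with this property, then
$\Sel(\bQ,E[p])\cong\bigoplus_{\ell\mid d}E(\bF_\ell)/p$. Sakamoto \cite{Sak}
proved the second conjecture and showed that the first is equivalent to the
Iwasawa main conjecture.

Kim \cite{Kim} and Kim--Pollack \cite{KP} determined $\Sel$ for any reduction
type, provided that $p$ is odd, the $p$-adic image contains
$\mathrm{SL}_2(\bZ_p)$, and the Kurihara numbers do not all vanish. The last
condition is equivalent to the main conjecture at the trivial character.
Burungale--Castella--Grossi--Skinner \cite{BCGS} and Castella--Sano \cite{CS}
deduced from the main conjecture that the least valuation of the Kurihara
numbers is $\ord_p\Tam(E)$. Most recently, Kurihara and Sakamoto \cite{KS} proved
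a structure theorem and a refinement of the second conjecture for good odd $p$,
assuming surjectivity and the main conjecture.

We modify the Kurihara numbers in two ways. First, we allow $k_\ell>0$ and
divide by $p^{k(d)}$. Second, we differentiate in the cyclotomic direction. To do
this for every reduction type we use local points. For
$u\in\bQ_p(\mu_{p^s})$ with $s\geq1$, put
\[
\delta_d(u):=\frac1{p^s}\sum_{b\bmod p^s}
\Tr_{\bQ_p(\mu_{p^s})/\bQ_p}(u\zeta_{p^s}^{-b})
\sum_{a\in(\bZ/d)^\times}\Big[\frac ad+\frac b{p^s}\Big]
\prod_{\ell\mid d}\log_\ell(a),
\]
where $\zeta_M:=e^{2\pi\sqrt{-1}/M}$. This does not depend on $s$. Let
$K_\infty=\bigcup_n K_n$ be the cyclotomic $\bZ_p$-extension of $\bQ_p$, and let
$\gamma$ generate its Galois group $\Gamma$. Put
$\cL:=\log_\omega(E(K_\infty))\subset K_\infty$, and put
$\cE_q:=\#E^{\rm ns}(\bF_q)/q$ for any prime $q$. By Lemma \ref{lem:points}, we
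can fix elements $u_{i,n}\in K_\infty$ $(i,n\geq0)$ with
\[
(\gamma^{-1}-1)^iu_{i,n}\equiv\cE_p^{-1}\pmod{p^n\cL}.
\]
This condition involves only $E/\bQ_p$.

\begin{definition}
We put $\delta_d^{(i,n)}:=p^{-k(d)}\delta_d(u_{i,n})$ and
\[
\partial^{(i)}(\nu):=\inf_{h}\,\liminf_{n\to\infty}\,\lim_{m\to\infty}\,
\min\{\ord_p\delta^{(i,n)}_d\mid d\in\cN_m,\ \nu(d)\leq\nu,\ k(d)\leq h\}.
\]
\end{definition}

For $i=0$ one may use $p^{-k(d)}\widetilde\delta_d$ in place of
$\delta_d^{(0,n)}$ (Proposition \ref{prop:rec}).

Put $\Lambda:=\bZ_p[[\Gamma]]$ and $t:=\gamma-1$. Let $\mathbf H^i$ be the
Iwasawa cohomology of $T_p(E)$ over $\bZ[1/p]$, and let
$z\in\mathbf H^1\otimes\bQ$ be Kato's zeta element. Let
$\Delta\in\mathrm{Frac}(\Lambda)$ generate the fractional ideal
$\mathrm{char}(\mathbf H^1/\Lambda z)\,\mathrm{char}(\mathbf H^2)^{-1}$. The main
conjecture says that $\Delta\in\Lambda^\times$. We put
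\[
e:=\ord_t(\Delta)\geq0,\qquad \Delta^*:=(\Delta/t^e)|_{t=0}.
\]
Finally, let $Z\subset\Sel$ consist of the classes $c$ such that
$c(g)\in(g-1)E[p^\infty]$ for every $g\in G_\bQ$ that acts on $T_p(E)$ as a
non-trivial unipotent element.

\begin{theorem}\label{thm:str}
Let $E/\bQ$ be an elliptic curve without complex multiplication and let $p$ be
any prime.
\begin{itemize}
\item[(1)] There are $i$ and $\nu$ with $\partial^{(i)}(\nu)<\infty$, and the
least such $i$ is $e$. Put $\partial:=\partial^{(e)}$.
\item[(2)] The corank $r$ of $\Sel$ is the least $\nu$ with
$\partial(\nu)<\infty$.
\item[(3)] The numbers $\lambda_j:=\frac12(\partial(r+2j-2)-\partial(r+2j))$ are
non-negative integers, and almost all of them are zero. The group $Z$ is finite,
and $\Sel/Z$ has a subgroup of index at most $\#Z$ isomorphic to
\[
(\bQ_p/\bZ_p)^r\oplus\bigoplus_{j\geq1}(\bZ/p^{\lambda_j})^2 .
\]
\item[(4)] We have $Z=0$, so that this group is isomorphic to $\Sel$, in each of
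the following cases: $p\geq13$; $p$ is odd and $E[p]$ is irreducible; $p=2$ and
$G_\bQ\to\mathrm{Aut}(T_2(E))$ is surjective.
\end{itemize}
\end{theorem}

Thus the modular symbols first determine $e$, and then they determine the Selmer
group whatever the value of $e$ is.

Put $\partial(\infty):=\min_\nu\partial(\nu)$. For fixed $n$, call $d$
\emph{$\delta$-minimal} if $\ord_p\delta_d^{(e,n)}=\partial(\infty)$ and no
proper divisor of $d$ has this property. Put
$\overline E_\ell:=E(\bF_\ell)/(pE(\bF_\ell)+E[p^{k_\ell}])$. This group has
order $p$ if $\ell\in\cP_m$ and $m>2k_\ell$, and it is $E(\bF_\ell)/p$ if
$k_\ell=0$. Sakamoto's theorem extends as follows.

\begin{theorem}\label{thm:min}
Suppose that $E$ has no complex multiplication and that $Z=0$. Fix $h$, take $n$
sufficiently large, and then take $m$ sufficiently large. For every
$\delta$-minimal $d\in\cN_m$ with $\nu(d),k(d)\leq h$, the natural sequence
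\[
0\longrightarrow E(\bQ)_{\rm tors}/p\longrightarrow\Sel(\bQ,E[p])
\longrightarrow\bigoplus_{\ell\mid d}\overline E_\ell\longrightarrow0
\]
is exact. In particular, $\dim\Sel(\bQ,E[p])=\nu(d)+\dim E(\bQ)[p]$. If $h$ is
large enough, such integers $d$ exist.
\end{theorem}

The least valuation is given by the next theorem. Under the main conjecture, it
is Kurihara's first conjecture in the refined form studied in \cite{BCGS,CS}, now
without hypothesis (b).

\begin{theorem}\label{thm:const}
If $E$ has no complex multiplication, $p$ is odd and $Z=0$, then
\[
\partial(\infty)=\ord_p\big(\Delta^*\cdot\Tam(E)/(\#E(\bQ)_{\rm tors})^2\big).
\]
\end{theorem}

For a curve with complex multiplication the Galois image has no non-trivial
unipotent element, so other primes are needed. Let $\cQ_m$ be the set of primes
$q\nmid Np$ such that $q\equiv1\pmod{p^m}$ and every prime factor of $Np$ is a
$p^m$-th power modulo $q$. Put
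\[
M_i(q):=\sum_{a=1}^{q-1}[a/q]\log_q(a)^i .
\]
We say that $M_i$ \emph{tends to zero} if $M_i(q_j)\to0$ in $\bQ_p$ for every
sequence $q_j\in\cQ_j$ along which $\ord_p\#E(\bF_{q_j})$ is bounded.

\begin{theorem}\label{thm:cm}
Let $E/\bQ$ be any elliptic curve and $p$ any prime. Then $M_i$ tends to zero
for $i<r$, and $M_r$ tends to zero if and only if $e>0$. If $E$ has complex
multiplication, then $r$ is the least $i$ for which $M_i$ does not tend to zero.
\end{theorem}

The vanishing for $i<r$ is a limiting form of the Mazur--Tate vanishing
conjecture \cite{MT}, for which see \cite{Ota,BH}. The point of Theorem
\ref{thm:cm} is that the bound is attained, and at prime conductors.

\begin{remark}
We do not prove that $e=0$ in general; our results avoid this question. The
thresholds for $n$ and $m$ come from a compactness argument and are not
explicit. In particular, we do not reprove the statements at a specified level
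$m$ which \cite{Sak,Kim,KS} obtain under their hypotheses. For curves with
complex multiplication we determine only the corank.
\end{remark}

\begin{remark}
Our arguments use several earlier ideas. Core vertices and their connectedness
come from Mazur--Rubin \cite{MR} and Howard's appendix to that memoir. Patched
cohomology is due to Sweeting \cite{Sw}; Angurel \cite{An} applies it to Kato's
Kolyvagin system when the image is large. Skew-symmetric relation matrices for
Selmer groups appear in \cite{Kur14}, and the pairing of zeta elements with local
points appears in \cite{Kur02}. The specialization near the trivial character in
\S\ref{sec:const} follows \cite{BCGS,CS}. The comparison of zeta elements with
determinants in tame families, which we use in the appendix, occurs for example
in \cite{BH,BT26}.
\end{remark}

In \S\ref{sec:koly} we prove a rigidity theorem for Kolyvagin systems that needs
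only an open Galois image. In \S\ref{sec:zeta} we construct a Kolyvagin system
from zeta elements, divide it by $t^e$, and relate the quotient to the numbers
$\delta_d^{(e,n)}$. Theorems \ref{thm:str}--\ref{thm:const} are proved in
\S\ref{sec:main}, and Theorem \ref{thm:cm} in Appendix \ref{sec:app}.

\section{Kolyvagin systems for an open Galois image}\label{sec:koly}

Put $T:=T_p(E)$, $V:=T\otimes\bQ$ and $W:=E[p^\infty]$. Let $G$ be the image of
$G_\bQ$ in $\mathrm{Aut}(T)$. The representation $V$ is absolutely irreducible,
and $G$ contains an open subgroup of the scalars. Hence a fixed power of $p$
kills every $H^1(G,E[p^m])$. We fix a basis of $\bZ_p(1)$ and write
$\langle\,,\rangle$ for the Weil pairing. Let $S$ consist of $\infty$ and the
primes dividing $Np$. Let $G_{S,d}$ be the Galois group of the maximal extension
of $\bQ$ unramified outside $S$ and $d$, and put $G_S:=G_{S,1}$.

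We identify $\Gamma$ with the Galois group of the cyclotomic $\bZ_p$-extension
$\bigcup_n\bQ_n$ of $\bQ$. The group $G_\bQ$ acts on the group ring of an abelian
Galois group through the inverse of the tautological character. Put
$\bT:=T\otimes\Lambda$ and $\Lambda_\bQ:=\Lambda[1/p]$, which is a principal
ideal domain.

\subsection{Patched cohomology}\label{sec:patch}

Fix a non-principal ultrafilter on the positive integers. The words ``most $j$''
and limits over $j$ refer to it. An \emph{ultraprime} $\fl$ is a sequence of
primes $\ell_j\notin S$ with $\ell_j\equiv1\pmod{p^j}$, up to equality for most
$j$. For $\ell=\ell_j$ we choose a decomposition group, a Frobenius $\Fr_\ell$ in
it which fixes $\mu_\ell$, and an inertia element $\iota_\ell$ with
$\log_\ell(\iota_\ell)=1$. Let $g_\fl\in G_S$ be the limit of the
$\Fr_{\ell_j}$, and let $\tau_\fl\in G$ be its image.

We write finite sets $\fd$ of ultraprimes multiplicatively, so that $1$ is the
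empty set, and we put $\nu(\fd):=\#\fd$. Such a set gives a sequence of integers
$d_j$, square-free for most $j$. For a finite $p$-primary $G_S$-module $M$, let
$H^i(\fd,M)$ be the ultraproduct of the groups $H^i(G_{S,d_j},M)$. Define
$H^i(\bQ_\fl,M)$ in the same way. The groups in these ultraproducts have bounded
order, so the ultraproducts are finite. We extend the definitions to compact and
discrete modules by inverse and direct limits, and put
$H^i(\fd,V):=H^i(\fd,T)\otimes\bQ$.

Ultraproducts, direct limits, and inverse limits of finite groups are exact.
Therefore long exact sequences, local duality and Poitou--Tate duality hold for
these groups (see also \cite[\S2]{Sw}). Evaluating cocycles at $\Fr_\ell$ and
$\iota_\ell$ gives
\begin{equation}\label{eq:local}
H^1(\bQ_\fl,M)=M/(\tau_\fl-1)M\oplus M^{\tau_\fl}.
\end{equation}
The first summand is the unramified part, and $H^1(\fd,M)$ is the subgroup of
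classes in $H^1(\fd\fl,M)$ unramified at $\fl$. In particular, $H^1(\fd,\bT)$ is
finitely generated over $\Lambda$. For an irreducible distinguished polynomial
$g$ we have $H^0(\bQ,\bT/g)=0$. Hence $H^1(\fd,\bT)\otimes\bQ$ is free over
$\Lambda_\bQ$.

\subsection{Selmer modules}

From here to the end of \S\ref{sec:main}, the curve $E$ has no complex
multiplication, so $G$ is open in $\mathrm{Aut}(T)$ by Serre's theorem. We use
only those ultraprimes for which $\ell_j\in\cP_j$ and $k_{\ell_j}$ is a constant
$k_\fl$ for most $j$. Then $\tau_\fl$ is a non-trivial unipotent element. Put
$k(\fd):=\sum_{\fl\in\fd}k_\fl$.

Let $A$ be either $\Lambda$ or $A_\alpha:=\Lambda/(t-\alpha)\cong\bZ_p$, where
$\alpha\in p\bZ_p$ is close to $0$. Put $T_A:=\bT\otimes_\Lambda A$. Choose a
generator $\varepsilon$ of $T^{\tau_\fl}$, and define surjections
$f_\fl,s_\fl\colon H^1(\bQ_\fl,T_A)\to A$ by
\[
f_\fl(c):=u_\fl\langle\varepsilon,c(\Fr)\rangle,\qquad
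c(\iota)=s_\fl(c)\,\varepsilon .
\]
Up to a unit, the Tate pairing on $H^1(\bQ_\fl,T)$ is
$\langle c(\Fr),c'(\iota)\rangle-\langle c(\iota),c'(\Fr)\rangle$. We choose
$u_\fl\in\bZ_p^\times$ so that it equals
\begin{equation}\label{eq:pairing}
f_\fl(c)s_\fl(c')+s_\fl(c)f_\fl(c').
\end{equation}
There is $b_\fl\in\bZ_p$ with $\ord_pb_\fl=k_\fl$ such that
$(\tau_\fl-1)c(\Fr)=b_\fl f_\fl(c)\varepsilon$ for all $c$.

Put
\[
H_\fd(A):=\{c\in H^1(\fd,T_A)\mid f_\fl(c)=0\text{ for all }\fl\in\fd\}.
\]
Let $\cX_\fd(A)$ be the Pontryagin dual of the dual Selmer group. That group
consists of the classes in $H^1(\fd,\Hom(T_A,\mu_{p^\infty}))$ which vanish at
$S$ and are orthogonal to $\ker f_\fl$ at each $\fl\in\fd$.

Let $\fl\notin\fd$, and let $H_\fd^\fl$ and $\cX_\fd^\fl$ be the modules obtained
by relaxing the condition on $T_A$ at $\fl$. Global duality
\cite[Theorem 2.3.4]{MR} gives exact sequences
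\begin{equation}\label{eq:PT}
\begin{aligned}
0\to H_\fd(A)\to H_\fd^\fl(A)&\xrightarrow{s_\fl}A\to\cX_\fd(A)
\to\cX_\fd^\fl(A)\to0,\\
0\to H_{\fd\fl}(A)\to H_\fd^\fl(A)&\xrightarrow{f_\fl}A\to\cX_{\fd\fl}(A)
\to\cX_\fd^\fl(A)\to0.
\end{aligned}
\end{equation}
The groups $H^2(\bQ_v,T_A)$ for $v\in S$ are torsion over $A$. So the Euler
characteristic formula gives
\begin{equation}\label{eq:rank}
\rank_AH_\fd(A)=1+\rank_A\cX_\fd(A)
\end{equation}
for $\fd=1$, and \eqref{eq:PT} then gives it for every $\fd$.

Let $\mathcal O$ be $A_\alpha$, or the localization of $\Lambda_\bQ$ at a maximal
ideal $\fp$. We write $\ord$ and $\len$ for valuation and length over
$\mathcal O$, with a subscript $\fp$ when needed. If $H_\fd(A)$ has rank one and
$y\in H_\fd(A)\otimes\bQ$, then $\ind(y)$ denotes the valuation of $y$ relative
to a generator of $H_\fd(A)\otimes\mathcal O$ modulo torsion.

\begin{lemma}\label{lem:edge}
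Let $y\in H_\fd(A)\otimes\bQ$ and $y'\in H_{\fd\fl}(A)\otimes\bQ$ satisfy
$s_\fl(y')=b_\fl f_\fl(y)\neq0$. Then $H_\fd(A)$ and $H_{\fd\fl}(A)$ have the
same rank. If this rank is one, then
\[
\ind(y')-\len\cX_{\fd\fl}(A)=\ord(b_\fl)+\ind(y)-\len\cX_\fd(A).
\]
\end{lemma}

\begin{proof}
Both $s_\fl$ and $f_\fl$ are non-zero on $H_\fd^\fl$, which gives the first
claim. Suppose that the rank is one. We compute the colength of the image of
$(f_\fl,s_\fl)\colon H_\fd^\fl\otimes\mathcal O\to\mathcal O^2$ by projecting to
either factor, and obtain
\[
\ord f_\fl(H_\fd)+\ord s_\fl(H_\fd^\fl)
=\ord s_\fl(H_{\fd\fl})+\ord f_\fl(H_\fd^\fl).
\]
By \eqref{eq:PT}, this says
$\ord f_\fl(H_\fd)+\len\cX_\fd=\ord s_\fl(H_{\fd\fl})+\len\cX_{\fd\fl}$. The
formula follows, because $\ord f_\fl(y)=\ind(y)+\ord f_\fl(H_\fd)$ and similarly
for $y'$.
\end{proof}

The lemma is an exact equality although it assumes only that $f_\fl(y)\neq0$.
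This is why we never need to choose primes which detect classes modulo $p$.

\subsection{Core vertices}

We call $\fd$ a \emph{core vertex} if $\cX_\fd(A_0)$ is finite. By
\eqref{eq:rank}, this means that $V_\fd:=H_\fd(A_0)\otimes\bQ$ is a line.

We have $H^1(\bQ_v,V)=0$ for $v\in S\setminus\{p\}$. So reciprocity and
\eqref{eq:pairing} show that $\loc_p(V_\fd)$ is isotropic in the plane
$H^1(\bQ_p,V)$. Hence $\loc_p$ has a non-zero kernel on $V_\fd$ if $\fd$ is not a
core vertex. If $\fd$ is a core vertex, then $\loc_p$ is injective on $V_\fd$,
since a line in the kernel would give a copy of $\bQ_p/\bZ_p$ in the dual Selmer
group.

\begin{lemma}\label{lem:control}
The set $\fd$ is a core vertex if and only if $\cX_\fd(\Lambda)_{(t)}=0$.
\end{lemma}

\begin{proof}
Put $\mathbb W:=\Hom(\bT,\mu_{p^\infty})$. The map
$H^1(\fd,W)\to H^1(\fd,\mathbb W)[t]$ is surjective. Its kernel is
$H^0(\bQ,\mathbb W)/t$, which is finite because $E(\bQ)[p^\infty]$ is finite. In
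the same way, the local kernels at $v\in S$ are finite. At $\fl\in\fd$, the
condition $\ker f_\fl$ for $\Lambda$ surjects onto the one for $A_0$, so the dual
condition for $W$ is the inverse image of the one for $\mathbb W$. Hence
$\cX_\fd(\Lambda)/t\to\cX_\fd(A_0)$ has finite kernel and cokernel.
\end{proof}

\begin{lemma}\label{lem:cheb}
Let $c_1,\dots,c_a\in H^1(\fd,V)$ be non-zero. There is $\fl\notin\fd$ such that
$f_\fl(c_i)\neq0$ for all $i$.
\end{lemma}

\begin{proof}
We may assume that $c_i\in H^1(\fd,T)$. Put $F:=\bQ(W)$. Choose $g\in G_\bQ$
acting on $T$ as a non-trivial unipotent element, and let $\varepsilon$ generate
its fixed line. Represent $c_i$ modulo $p^m$ by cocycles $c_{i,j,m}$.

The images $c_{i,j,m}(G_F)\subset T/p^m$ agree for most $j$. Their inverse limit
is a $G$-stable submodule of $T$. It is non-zero, because a fixed power of $p$
kills all the groups $H^1(G,T/p^m)$. Therefore it is open in $T$.

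Similarly, the sets
\[
\{(\langle\varepsilon,c_{i,j,m}(gh)\rangle)_i\mid h\in G_F\}\subset(\bZ/p^m)^a
\]
agree for most $j$. Their inverse limit is a coset of a submodule of $\bZ_p^a$,
and by the previous paragraph no coordinate is constant on it. So it contains a
point whose coordinates are all non-zero modulo some $p^m$. For most $j$, this
point modulo $p^m$ is attained at some $h_j\in G_F$. By the Chebotarev density
theorem, there is a prime $\ell_j\nmid Npd_j$ whose Frobenius is $gh_j$ on the
field cut out by $E[p^j]$ and the $c_{i,j,m}$. Take $\fl=(\ell_j)_j$.
\end{proof}

Suppose that $\fd$ is a core vertex and that $f_\fl(V_\fd)\neq0$. By
\eqref{eq:PT}, $H_\fd^\fl(A_0)$ has rank two, and $V_\fd$ and $V_{\fd\fl}$ are
distinct lines. Thus $\fd\fl$ is a core vertex and $s_\fl(V_{\fd\fl})\neq0$. We
call such a pair $(\fd,\fd\fl)$ a \emph{core edge}.

\begin{lemma}\label{lem:conn}
Any two core vertices $\fd$ and $\fd'$ are joined by a path of core edges.
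\end{lemma}

\begin{proof}
We argue by induction on the size of the symmetric difference. We may assume that
there is $\fl\in\fd'\setminus\fd$. Let $y$ span $V_\fd$ and let $y'$ span
$V_{\fd'}$. If $f_\fl(y)\neq0$, we replace $\fd$ by $\fd\fl$.

Suppose that $f_\fl(y)=0$. Take $c\in H_\fd^\fl(A_0)\otimes\bQ$ with
$s_\fl(c)\neq0$. By reciprocity, $\loc_p(c)$ is orthogonal to the non-zero
isotropic vector $\loc_p(y)$. After subtracting a multiple of $y$, we may
therefore assume that $\loc_p(c)=0$. Choose $\fq\notin\fd\cup\fd'$ such that
$f_\fq$ is non-zero on $y$, $y'$ and $c$. Then $(\fd,\fd\fq)$ and
$(\fd',\fd'\fq)$ are core edges. Let $y''$ span $V_{\fd\fq}$. Reciprocity for
$y''$ and $c$ reads
\[
s_\fq(y'')f_\fq(c)+f_\fl(y'')s_\fl(c)=0 .
\]
The first term is non-zero, so $(\fd\fq,\fd\fq\fl)$ is a core edge. Now apply the
induction hypothesis to $\fd\fq\fl$ and $\fd'\fq$.
\end{proof}

\subsection{Rigidity}

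A \emph{Kolyvagin system} is a family $\kappa_\fd\in H_\fd(\Lambda)\otimes\bQ$
such that
\[
s_\fl(\kappa_{\fd\fl})=b_\fl f_\fl(\kappa_\fd)\qquad(\fl\notin\fd).
\]
We call $(\fd,\fd\fl)$ a \emph{$\kappa$-edge} if this element is non-zero. We
write $\kappa_\fd(\alpha)$ for the image of $\kappa_\fd$ in
$H_\fd(A_\alpha)\otimes\bQ$.

\begin{theorem}\label{thm:rigid}
Let $\kappa$ be a Kolyvagin system with $\kappa_1\neq0$.
\begin{itemize}
\item[(1)] The set of $\fd$ with $\kappa_\fd\neq0$ contains all core vertices and
is connected by $\kappa$-edges. For $\fd$ in this set, $H_\fd(\Lambda)$ has rank
one, and $\ind_\fp(\kappa_\fd)-\len_\fp\cX_\fd(\Lambda)$ is independent of $\fd$
for each maximal ideal $\fp$ of $\Lambda_\bQ$.
\item[(2)] Suppose that this difference is $0$ for $\fp=(t)$. Then
$\kappa_\fd(0)\neq0$ exactly when $\fd$ is a core vertex, and
\[
I(\kappa):=\ind(\kappa_\fd(0))-k(\fd)-\len\cX_\fd(A_0)
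\]
is independent of the core vertex $\fd$.
\end{itemize}
\end{theorem}

\begin{proof}
The submodule $H_\fd(\Lambda)$ is saturated in $H^1(\fd,\bT)$, so
\begin{equation}\label{eq:inj}
(H_\fd(\Lambda)\otimes\bQ)/t\longrightarrow V_\fd
\end{equation}
is injective.

Suppose that $\kappa_\fd\neq0$ and that $\fd$ is not a core vertex. Write
$\kappa_\fd=t^iy$ with $y(0)\neq0$, and take a non-zero $c\in V_\fd$ with
$\loc_p(c)=0$. Choose $\fl$ such that $f_\fl$ is non-zero on $y(0)$ and on $c$.
Then $(\fd,\fd\fl)$ is a $\kappa$-edge. Reciprocity against $c$ shows that
$s_\fl$ vanishes on $H^\fl_\fd(A_0)$. Hence $V_{\fd\fl}$ is the kernel of $f_\fl$
on $V_\fd$, and it has smaller dimension. Repeating this, we join $\fd$ to a core
vertex by $\kappa$-edges.

At a core vertex, $H_\fd(\Lambda)$ has rank one and \eqref{eq:inj} is bijective,
by \eqref{eq:rank}. Therefore a core edge is a $\kappa$-edge as soon as $\kappa$
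is non-zero at one of its ends. Since $\kappa_1\neq0$, Lemma \ref{lem:conn} gives
the first sentence of (1). The second follows from Lemma \ref{lem:edge}, because
$b_\fl$ is a unit in $\Lambda_\bQ$.

In case (2), we have $\ind_{(t)}(\kappa_\fd)=\len_{(t)}\cX_\fd(\Lambda)$ whenever
$\kappa_\fd\neq0$. So the first claim follows from Lemma \ref{lem:control}. The
second follows from Lemma \ref{lem:conn} and from Lemma \ref{lem:edge} with
$A=A_0$.
\end{proof}

\section{Construction of a Kolyvagin system related to modular symbols}
\label{sec:zeta}

\subsection{Zeta elements}\label{sec:kato}

Put $\vartheta_M:=M^{-1}\sum_{a\bmod M}[a/M]\zeta_M^{-a}$, and let $\sigma_a$ act
on roots of unity by $\zeta\mapsto\zeta^a$. For an even character $\chi$ modulo
$M$, Fourier inversion gives
\[
\sum_{a\in(\bZ/M)^\times}\chi(a)\sigma_a(\vartheta_M)=L_{(M)}(E,\chi,1)/\Omega,
\]
where the Euler factors at the primes dividing $M$ are omitted.

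For a prime $\ell\notin S$, let $G_\ell$ be a quotient of
$(\bZ/\ell)^\times/\{\pm1\}$ of $p$-power order. For square-free $d$, put
$G_d:=\prod_{\ell\mid d}G_\ell=\Gal(F_d/\bQ)$ and
$\bT_d:=T\otimes\Lambda[G_d]$. Let $\pi_\ell\colon\bT_d\to\bT_{d/\ell}$ be the
projection. By Shapiro's lemma, a class $y$ with coefficients in $\bT_d$ is a
norm-compatible family of classes $y_n$ over the fields $F_d\bQ_n$. We normalize
the dual exponential map $\exp^*$ at $p$ by $\omega$.

\begin{theorem}[Kato]\label{thm:kato}\
\begin{itemize}
\item[(1)] The $\Lambda_\bQ$-module $H^1(G_S,\bT)\otimes\bQ$ has rank one. It
contains a non-zero element $z$ such that $\exp^*(z_n)$ is the trace of
$\vartheta_{p^{n+2}}$ to $\bQ_n$. For every maximal ideal $\fp$ of $\Lambda_\bQ$
we have $\len_\fp\cX_1(\Lambda)\leq\ind_\fp(z)$.
\item[(2)] There are $r_E\in\bQ^\times$, an integer $c>1$ prime to $p$, and
classes $z_d\in H^1(G_{S,d},\bT_d)$ for $d$ prime to $cNp$, with the following
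properties. Put
\[
\mu:=r_E(c-\sigma_c)^2\prod_{q\mid N,\ q\neq p}(1-a_qq^{-1}\sigma_q^{-1}).
\]
Then $\exp^*(z_{d,n})$ is $\mu$ times the trace of $\vartheta_{dp^{n+2}}$ to
$F_d\bQ_n$, and
\[
\pi_\ell(z_d)=P_\ell\,z_{d/\ell},\qquad
P_\ell:=1-a_\ell\ell^{-1}\sigma_\ell^{-1}+\ell^{-1}\sigma_\ell^{-2}.
\]
For $d=1$ the class $z_d$ is $\mu z$.
\end{itemize}
\end{theorem}

Part (1) is \cite[Theorems 12.4 and 12.5(1)--(3)]{Kato}. Indeed, after inverting
$p$, the module $\cX_1(\Lambda)$ is the kernel of the surjection
$\mathbf H^2\to H^2(\bQ_p,\bT)$. Part (2) is
\cite[Proposition 8.12, Theorems 6.6 and 9.7]{Kato}, with both auxiliary integers
equal to $c\equiv1\pmod{6Np}$ and with an element of $\mathrm{SL}_2(\bZ)$ whose
modular symbol has non-zero plus part \cite[Theorem 13.6]{Kato}. Its last
sentence follows by comparing dual exponentials and using Rohrlich's theorem
\cite[Theorem 13.5]{Kato}. These results hold for all $E$ and $p$.

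Note that $\mu$ is non-zero at every character of finite order. Since
$H^2(\bQ_p,\bT)_{(t)}=0$, we also have
\begin{equation}\label{eq:e}
e=\ind_{(t)}(z)-\len_{(t)}\cX_1(\Lambda).
\end{equation}

\subsection{Derivative classes}

The construction in \cite[Appendix A]{MR} assumes that $T/(\Fr_\ell-1)T$ is
cyclic. We give a construction with cocycles which does not assume this.

\begin{proposition}\label{prop:deriv}
There is a Kolyvagin system with $\kappa^\natural_\fd\in H_\fd(\Lambda)$ and
$\kappa_1^\natural=\mu z$.
\end{proposition}

\begin{proof}
Fix a large $j$ and put $m:=j-2$. We consider $d\in\cN_j$ and take
$\#G_\ell=p^{m+1}$. Put
\[
\Lambda_m:=(\bZ/p^m)[\Gamma/\Gamma^{p^m}],\qquad
R_d:=\Lambda_m[X_\ell:\ell\mid d]/(X_\ell^2),\qquad
X_d:=\prod_{\ell\mid d}X_\ell .
\]
We map $\Lambda[G_d]$ to $R_d$ by sending $\sigma_a\in G_d$ to
$\prod_\ell(1+\log_\ell(a)X_\ell)$. The norm element of each $G_\ell$ maps to
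zero.

\emph{Step 1: changing the Euler factors.} Put
\[
P'_\ell:=\det(1-\Fr_\ell\mid\bT_{d/\ell})
=1-a_\ell\sigma_\ell^{-1}+\ell\sigma_\ell^{-2}.
\]
This is congruent to $P_\ell$ modulo $\ell-1$. As in \cite[Lemma 9.6.1]{Rub}, the
classes
\[
z'_d:=\sum_{d'\mid d}\mathrm{res}_{F_d/F_{d'}}
\Big(\prod_{\ell\mid d/d'}\frac{P'_\ell-P_\ell}{\#G_\ell}\cdot z_{d'}\Big)
\]
satisfy $\pi_\ell(z'_d)=P'_\ell z'_{d/\ell}$. Restriction is induced by
multiplication by a norm element. So $z'_d$ and $z_d$ have the same image with
coefficients in $T\otimes R_d$. The image of $P'_\ell$ in $R_{d/\ell}$ is
$(1-\sigma_\ell^{-1})^2$. It lies in $J^2$, where $J$ is the ideal generated by
the variables.

\emph{Step 2: compatible cocycles.} We choose cocycles $c_d$ representing $z'_d$
such that $\pi_\ell(c_d)=P'_\ell c_{d/\ell}$, by induction on $\nu(d)$. For an
arbitrary representative, $\pi_\ell(c_d)-P'_\ell c_{d/\ell}$ is the coboundary of
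some $y_\ell\in\bT_{d/\ell}$. These modules have no invariants, so $y_\ell$ is
unique and $\pi_qy_\ell=\pi_\ell y_q$. Decomposing each $\bZ_p[G_\ell]$ into
$\bZ_p$ and its augmentation ideal, we find $y\in\bT_d$ with $\pi_\ell y=y_\ell$
for all $\ell$. We subtract the coboundary of $y$.

The image of $c_d$ in $T\otimes R_d$ is $X_d\kappa_d$ for a cocycle $\kappa_d$
with values in $T\otimes\Lambda_m$. Indeed, by induction and $JX_{d/\ell}=0$, this
image vanishes when any one $X_\ell$ is set to zero.

\emph{Step 3: local triviality.} Let $\ell\nmid d$. The image of $P'_\ell$ in
$\bF_p[[\Gamma]]$ is non-zero, so $\Fr_\ell-1$ is injective on $\bT_d/p$. Hence
$\Fr_\ell-1$ and $\Fr_\ell-\ell$ are injective on $\bT_d$, and
$\bT_d/(\Fr_\ell-1)$ has no $p$-torsion. It follows that both
$H^1(\bQ_\ell,\bT_d)$ and
$H^1(\bQ_\ell,\bT_{d\ell})=H^1(F_\ell\otimes\bQ_\ell,\bT_d)$ are unramified and
equal to $\bT_d/(\Fr_\ell-1)$. The map $\pi_\ell$ between them is multiplication
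by $\#G_\ell$, which is injective. As $P'_\ell$ kills this module, we get
$\loc_\ell(z'_{d\ell})=0$.

\emph{Step 4: the local relation.} By Step 3, $c_{d\ell}(g)=(g-1)\beta_d$ on the
decomposition group at $\ell$, for some $\beta_d\in\bT_{d\ell}$. The element
$\beta_d$ is unique, since $\Fr_\ell-1$ is injective. Applying the projections, we
find
\[
\pi_q\beta_d=P'_q\beta_{d/q}\quad(q\mid d),\qquad
\pi_\ell\beta_d=-\mathrm{adj}(1-\Fr_\ell)\,c_d(\Fr_\ell),
\]
where $\mathrm{adj}$ is the adjugate. We have $J^2X_{d/q}=0$ in $R_{d\ell/q}$. So
the first relation shows by induction that $\beta_d$ maps to
$X_d(\beta+\beta'X_\ell)$, with $\beta,\beta'\in T\otimes\Lambda_m$. On $T/p^m$ we
have $\mathrm{adj}(1-\Fr_\ell)=\Fr_\ell-1$. So the second relation gives
$\beta=-(\Fr_\ell-1)\kappa_d(\Fr_\ell)$. Comparing coefficients of $X_{d\ell}$ in
$c_{d\ell}(g)=(g-1)\beta_d$ now yields
\[
\kappa_{d\ell}(\Fr_\ell)=(\Fr_\ell-1)\beta',\qquad
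\kappa_{d\ell}(\iota_\ell)=(\Fr_\ell-1)\kappa_d(\Fr_\ell).
\]

Let $\kappa^\natural_\fd\in H^1(\fd,\bT)$ be the class defined by the sequence
$\kappa_{d_j}$. The last display says that $f_\fl(\kappa^\natural_{\fd\fl})=0$ and
$s_\fl(\kappa^\natural_{\fd\fl})=b_\fl f_\fl(\kappa^\natural_\fd)$.
\end{proof}

By Theorems \ref{thm:rigid}(1) and \ref{thm:kato}(1) and by \eqref{eq:e}, every
non-zero $\kappa^\natural_\fd$ satisfies
\[
\ind_\fp(\kappa^\natural_\fd)\geq\ind_\fp(\mu z)-\len_\fp\cX_1(\Lambda)
\geq\ord_\fp(\mu t^e)
\]
for all $\fp$. We may therefore define a Kolyvagin system by
\begin{equation}\label{eq:kappa}
\kappa_\fd:=(\mu t^e)^{-1}\kappa_\fd^\natural\in H_\fd(\Lambda)\otimes\bQ .
\end{equation}
By \eqref{eq:e}, it satisfies the hypothesis of Theorem \ref{thm:rigid}(2). From
now on, $\kappa$ denotes this system.

\subsection{Local points}

\begin{lemma}\label{lem:points}
The operator $\gamma-1$ is surjective on
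$K_\infty/\cL\cong E(K_\infty)\otimes\bQ_p/\bZ_p$.
\end{lemma}

\begin{proof}
Let $V'\subset V$ be the smallest $G_{\bQ_p}$-stable subspace such that inertia
acts on $V/V'$ through a finite group, and let $W'$ be its image in $W$. By Coates
and Greenberg \cite[Proposition 4.3]{CG}, the group
$E(K_\infty)\otimes\bQ_p/\bZ_p$ is the image of $H^1(K_\infty,W')$ in
$H^1(K_\infty,W)$. The Hochschild--Serre spectral sequence embeds the coinvariants
$H^1(K_\infty,W')_\Gamma$ in $H^2(\bQ_p,W')$. The latter is dual to
$H^0(\bQ_p,\Hom(W',\mu_{p^\infty}))$.

If $E$ is potentially supersingular, then $V'=V$ and this group is zero. Otherwise
$V'$ is a line and $\Hom(W',\mu_{p^\infty})$ is a lattice in $V/V'$. The character
on $V/V'$ is non-trivial unless $E$ has split multiplicative reduction. So only
that case remains.

In that case $E(K_\infty)\otimes\bQ_p/\bZ_p$ is the quotient of
$H^1(K_\infty,W')=K_\infty^\times\otimes\bQ_p/\bZ_p$ by $q_E\otimes\bQ_p/\bZ_p$,
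where $q_E$ is the Tate period. The coinvariants of
$K_\infty^\times\otimes\bQ_p/\bZ_p$ embed in $\bQ_p/\bZ_p$. The maps
$p^{-n}\log_p\circ N_{K_n/\bQ_p}$ define a $\Gamma$-invariant homomorphism
$K_\infty^\times\to\bZ_p$. It sends $q_E$ to $\log_pq_E$, which is non-zero by
\cite{BDGP}. Hence the image of $q_E\otimes\bQ_p/\bZ_p$ in the coinvariants is
non-zero and divisible, and so it is the whole group.
\end{proof}

Since $K_\infty/p^n\cL\cong K_\infty/\cL$, the elements $u_{i,n}$ exist. For
$y\in H^1(\bQ_p,\bT)\otimes\bQ$ and $u\in K_n$, put
\[
(y,u):=\Tr_{K_n/\bQ_p}(\exp^*(y_n)u).
\]
This is independent of $n$, and $(ty,u)=(y,(\gamma^{-1}-1)u)$. For
$u=\log_\omega P$ it is the Tate pairing of $y_n$ with $P$. In particular,
$(y,\cL)\subset\bZ_p$ when $y$ is integral.

\subsection{Relation with modular symbols}\label{sec:rel}

Put $\delta_\fd(u):=\lim_j\delta_{d_j}(u)$ and
$\widetilde\delta_\fd:=\lim_j\widetilde\delta_{d_j}$. These limits exist because
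the denominators are bounded. We also put
\[
\delta(\fd):=(-1)^{\nu(\fd)}\cE_p^{-1}\exp^*(\kappa_\fd(0))\in\bQ_p .
\]

\begin{proposition}\label{prop:rec}
There is a constant $c_0$, independent of $\fd$ and $n$, such that
\[
\delta_\fd(u_{e,n})\equiv\delta(\fd),\qquad
\delta_\fd(u_{i,n})\equiv0\quad(i<e)\pmod{p^{n-c_0}\bZ_p}.
\]
Moreover, $\widetilde\delta_\fd=\delta(\fd)$ if $e=0$, and
$\widetilde\delta_\fd=0$ if $e>0$.
\end{proposition}

\begin{proof}
We first show that, for all $n$ and $u\in K_n$,
\begin{equation}\label{eq:rec}
\delta_\fd(u)=(-1)^{\nu(\fd)}(t^e\kappa_\fd,u).
\end{equation}
After scaling $u$, we may assume that $u/p^2$ is integral. Let $d=d_j$ and
$\eta:=\Tr_{\bQ(\mu_d)/F_d}(\zeta_d)$. Then $u\eta=\log_\omega P$ for a point
$P\in E(F_d\otimes K_n)$. For $x\in F_d\otimes K_n$ put
\[
\{x,u\}:=\sum_{\sigma\in G_d}
\Tr_{F_d\otimes K_n/\bQ_p}\big(x\,u\,\sigma(\eta)\big)\,\sigma .
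\]
Then $\{\exp^*z_{d,n},u\}$ is the $\bZ_p[G_d]$-valued Tate pairing of $z_{d,n}$
with $P$. This pairing is compatible with passage to $R_d$, where $z_d$ becomes
$X_d\kappa_d$. So its image is $X_d$ times the pairing of $\kappa_d$ with the norm
of $P$. That norm has logarithm $(-1)^{\nu(d)}u$. Hence, in
$\bQ_p[X_\fl:\fl\in\fd]/(X_\fl^2)$,
\begin{equation}\label{eq:rec1}
\lim_j\,\{\exp^*z_{d,n},u\}=(-1)^{\nu(\fd)}(\mu t^e\kappa_\fd,u)X_\fd .
\end{equation}

On the other hand, the trace of $\zeta_d^{a'-a}$ to $\bQ$ is
$\prod_{\ell\mid d}(\ell\cdot1_{a\equiv a'\bmod\ell}-1)$. Inserting this in the
definition of $\vartheta_{dp^s}$, with $s=n+2$, gives
\begin{equation}\label{eq:rec2}
\{\Tr\vartheta_{dp^{s}},u\}\equiv\Theta_d(u):=\frac1{p^s}\sum_{b\bmod p^s}
\Tr(u\zeta_{p^s}^{-b})\sum_{a\in(\bZ/d)^\times}
\Big[\frac ad+\frac b{p^s}\Big]\sigma_a .
\end{equation}
The congruence is modulo multiples of the norm elements of the $G_\ell$, with
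denominators bounded independently of $d$. These multiples vanish in the limit.

Now replace $u$ by $gu$, multiply by $g$, and sum over $g\in\Gal(K_n/\bQ_p)$. By
Theorem \ref{thm:kato}(2), \eqref{eq:rec1} and \eqref{eq:rec2}, we obtain
\[
\mu\sum_g\lim_j\Theta_{d_j}(gu)\,g
=(-1)^{\nu(\fd)}\mu X_\fd\sum_g(t^e\kappa_\fd,gu)\,g
\]
in $\bQ_p[\Gal(K_n/\bQ_p)][X_\fl]/(X_\fl^2)$. The limit of $\mu$ is a unit in this
ring. Therefore $\lim_j\Theta_{d_j}(u)=(-1)^{\nu(\fd)}(t^e\kappa_\fd,u)X_\fd$. The
coefficient of $X_\fd$ on the left is $\delta_\fd(u)$, which proves
\eqref{eq:rec}.

The Hecke relation at $p$ gives
\begin{equation}\label{eq:hecke}
\Theta_d(1)=(1-a_pp^{-1}\sigma_p^{-1}+1_{p\nmid N}\,p^{-1}\sigma_p^{-2})
\sum_{a\in(\bZ/d)^\times}[a/d]\sigma_a .
\end{equation}
The first factor has augmentation $\cE_p\neq0$, and the limit of $\Theta_{d_j}(1)$
is a multiple of $X_\fd$. So $\widetilde\delta_\fd=\cE_p^{-1}\delta_\fd(1)$, and
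the last sentence of the proposition follows from \eqref{eq:rec}.

It remains to bound denominators. Scaling $r_E$, we may assume that
$\mu\in\Lambda$. Choose $c_0$ such that $p^{c_0}$ kills the $p$-power torsion of
the finitely generated module $H^1(\bQ_p,\bT)/\mu t^e$. Since
$\kappa^\natural_\fd$ is integral, we have
$p^{c_0}\loc_p\kappa^\natural_\fd=\mu t^ey$ with $y$ integral. Multiplication by
$t$ is injective on $H^1(\bQ_p,\bT)$. So $\mu$ kills $y-p^{c_0}\loc_p\kappa_\fd$,
and this difference pairs to zero with $K_\infty$. Thus
$(\kappa_\fd,\cL)\subset p^{-c_0}\bZ_p$. For $i\leq e$ we conclude that
\[
(t^e\kappa_\fd,u_{i,n})\equiv(t^{e-i}\kappa_\fd,\cE_p^{-1})\pmod{p^{n-c_0}\bZ_p},
\]
and \eqref{eq:rec} completes the proof.
\end{proof}

\section{Main results}\label{sec:main}

\subsection{A formula for the valuation of $\delta(\fd)$}

Let $\Sel(\fd)\subset H^1(\fd,W)$ consist of the classes which lie in
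$E(\bQ_p)\otimes\bQ_p/\bZ_p$ at $p$, vanish at $S\setminus\{p\}$, and are
orthogonal to $\ker f_\fl$ at each $\fl\in\fd$. Thus $\Sel(1)=\Sel$.

\begin{theorem}\label{thm:formula}
Put $C:=I(\kappa)+\ord_p(\cE_p^{-1}\exp^*H^1(\bQ_p,T))$. For every $\fd$,
\[
\ord_p\delta(\fd)-k(\fd)=C+\len\Sel(\fd)\quad\text{in }\bZ\cup\{\infty\}.
\]
\end{theorem}

\begin{proof}
Global duality gives an exact sequence
\[
H_\fd(A_0)\longrightarrow\exp^*H^1(\bQ_p,T)\longrightarrow\Sel(\fd)^\vee
\longrightarrow\cX_\fd(A_0)\longrightarrow0 .
\]
If $\fd$ is not a core vertex, then $\kappa_\fd(0)=0$ and both sides of the
formula are infinite. Otherwise, the sequence shows that
\[
\ord_p\exp^*\kappa_\fd(0)=\ord_p\exp^*H^1(\bQ_p,T)+\ind(\kappa_\fd(0))
+\len\Sel(\fd)-\len\cX_\fd(A_0).
\]
Now apply Theorem \ref{thm:rigid}(2).
\end{proof}

\subsection{The group $Z$}

By the Chebotarev density theorem, every $g\in G_S$ acting on $T$ as a non-trivial
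unipotent element is $g_\fl$ for some $\fl$. So, by \eqref{eq:local}, $Z$ is the
group of Selmer classes which vanish at all our ultraprimes.

\begin{lemma}\label{lem:Z}
The group $Z$ is finite. It is zero in the cases listed in Theorem
\ref{thm:str}(4).
\end{lemma}

\begin{proof}
Let $c\in Z$, and let $h\in G_\bQ$ act trivially on $W$. Applying the definition
of $Z$ to $g$ and $gh$ gives $c(h)\in(g-1)W=T^g\otimes\bQ_p/\bZ_p$. As $G$ is
open, $T^g$ can be any saturated line in $T$. So $c(h)=0$, that is,
$Z\subset H^1(G,W)$. This group is killed by $\lambda-1$ for each scalar
$\lambda\in G$. Since $\Sel$ is cofinitely generated, $Z$ is finite.

For $p\geq13$, Lawson and Wuthrich \cite[Theorems 1 and 2]{LW} proved that
$H^1(\Gal(\bQ(E[p^i])/\bQ),E[p^i])=0$ for all $i$. Hence $H^1(G,W)=0$.

Let $p$ be odd and $E[p]$ irreducible. Then $E[p]$ is absolutely irreducible,
because complex conjugation has distinct eigenvalues. It suffices to find a scalar
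different from $1$ in the image $\overline G$ of $G$ modulo $p$, since $G$ then
contains its Teichm\"uller lift. If $p\mid\#\overline G$, then
$\overline G\supset\mathrm{SL}_2(\bF_p)$ by \cite[Proposition 15]{Se}. Suppose
that $p\nmid\#\overline G$ and that there is no such scalar. Then $\overline G$ is
isomorphic to its projective image, which is dihedral, $A_4$, $S_4$ or $A_5$. A
Klein four-group in $\mathrm{GL}_2(\bF_p)$ contains $-1$. So $\overline G$ is
dihedral of order $2a$ with $a\geq3$ odd. The determinant is surjective, which
forces $p=3$. But then $\overline G$ is a $2$-group, a contradiction.

Finally, let $G=\mathrm{GL}_2(\bZ_2)$. Let $g$ and $g'$ be the two elementary
matrices which topologically generate $\mathrm{SL}_2(\bZ_2)$. The map
$W\to(g-1)W\oplus(g'-1)W$ is surjective. So a class in $Z$ is represented by a
cocycle vanishing on $\mathrm{SL}_2(\bZ_2)$. This group has no invariants in $W$,
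and hence the class is zero.
\end{proof}

\subsection{An alternating matrix}\label{sec:matrix}

Since $\Sel$ is artinian, for every sufficiently large $\fd$ the kernel of
$\Sel\to\bigoplus_{\fl\in\fd}H^1(\bQ_\fl,W)$ is $Z$. Fix such a set $\fd$. Put
$H:=\bigoplus_{\fl\in\fd}\bZ_p^2$, with coordinates $(f_\fl,s_\fl)$ and with the
sum of the pairings \eqref{eq:pairing}. Let $M\subset H$ be the image of the
kernel of $\exp^*$ on $H^1(\fd,T)$, and let $\widetilde M$ be its saturation. Both
are isotropic by reciprocity.

For $\fe\subset\fd$, define $L_\fe\subset H$ by the equations $f_\fl=0$ for
$\fl\in\fe$ and $s_\fl=0$ for $\fl\notin\fe$. Global duality gives
\begin{equation}\label{eq:M}
0\longrightarrow H/(M+L_\fe)\longrightarrow\Sel(\fe)^\vee\longrightarrow Z^\vee
\longrightarrow0 .
\end{equation}

\begin{lemma}\label{lem:M}
The rank of $M$ is $\nu(\fd)$, and $[\widetilde M:M]\leq\#Z$.
\end{lemma}

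\begin{proof}
Define $\Sel^\fd$ like $\Sel$, but with the condition $H^1(\bQ_\fl,W)_{\rm div}$
at each $\fl\in\fd$. By global duality, $H/M$ is a submodule of $(\Sel^\fd)^\vee$
with quotient $Z^\vee$.

Let $B^-\subset B\subset B^+$ be the inverse images of
$Z\subset\Sel\subset\Sel^\fd$ in $H^1(\fd,E[p^m])$. The local conditions defining
$B$ are self-dual, and those defining $B^-$ and $B^+$ are dual to each other. At
$\fl\in\fd$, the condition for $B^+$ is the image of $H^1(\bQ_\fl,T)$. It contains
the unramified condition with index $p^m$. Global duality for $B\subset B^+$
therefore gives $\#B^+=p^{m\nu(\fd)}\#B^-$. Hence
$\#\Sel^\fd[p^m]=p^{m\nu(\fd)}\#Z[p^m]$ for all $m$. So $(\Sel^\fd)^\vee$ has rank
$\nu(\fd)$, and its torsion subgroup has order $\#Z$.
\end{proof}

Put $Y_\fe:=H/(\widetilde M+L_\fe)$. By \eqref{eq:M} and Lemma \ref{lem:M}, the
dual of $Y_1$ is a subgroup of $\Sel/Z$ of index at most $\#Z$, and
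\begin{equation}\label{eq:Y}
\len\Sel(\fe)=\len Z+\len(\widetilde M/M)+\len Y_\fe .
\end{equation}

\begin{lemma}\label{lem:alt}\
\begin{itemize}
\item[(1)] There is $\fe_0\subset\fd$ with $Y_{\fe_0}=0$.
\item[(2)] For any such $\fe_0$, there is an alternating matrix $D$ over $\bZ_p$,
indexed by $\fe_0$, such that $Y_\fe\cong\coker D[\fe_0\setminus\fe]$ for all
$\fe\subset\fe_0$. Here $D[\,\cdot\,]$ denotes a principal submatrix.
\item[(3)] We have $Y_1\cong\bZ_p^r\oplus\bigoplus_j(\bZ/p^{\lambda'_j})^2$ with
$\lambda'_1\geq\lambda'_2\geq\cdots$. The group $Y_\fe$ is infinite if
$\nu(\fe)<r$, and
\[
\min\{\len Y_\fe\mid\fe\subset\fd,\ \nu(\fe)\leq r+2j\}=2\sum_{i>j}\lambda'_i .
\]
\end{itemize}
\end{lemma}

\begin{proof}
(1) Let $U\subset\widetilde M/p$ be the common kernel of the $s_\fl$. Choose
$\fe_0$ such that $(f_\fl)_{\fl\in\fe_0}$ is a system of coordinates on $U$.
Suppose that $y\in\widetilde M/p$ lies in $L_{\fe_0}/p$. Pairing $y$ with $U$
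shows that $s_\fl(y)=0$ for $\fl\in\fe_0$. So $y\in U$, and then $y=0$. Counting
dimensions gives $Y_{\fe_0}=0$.

(2) The functions $f_\fl$ $(\fl\in\fe_0)$ and $s_\fl$ $(\fl\notin\fe_0)$ are
coordinates on $\widetilde M$. The remaining coordinates of $H$ are given in terms
of them by a matrix indexed by $\fd$. This matrix is skew-symmetric, because
$\widetilde M$ is isotropic. As its entries lie in $\bZ_p$, its diagonal is zero,
also for $p=2$. Let $D$ be its principal submatrix on $\fe_0$. The module $Y_\fe$
is the cokernel of $((f_\fl)_{\fl\in\fe},(s_\fl)_{\fl\notin\fe})$ on
$\widetilde M$. Eliminating those entries which are coordinates on $\widetilde M$
leaves $D[\fe_0\setminus\fe]$.

(3) The module $Y_1=\coker D$ has rank $r$, and it has the stated form because $D$
is alternating. For any $\fe$, the length of $Y_\fe$ is the valuation of the
determinant of $((f_\fl)_{\fl\in\fe},(s_\fl)_{\fl\notin\fe})$ on $\widetilde M$.
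The $s_\fl$ form a presentation matrix of $Y_1$. So Laplace expansion shows that
this determinant lies in $\mathrm{Fitt}^{\nu(\fe)}(Y_1)$. This gives the claim for
$\nu(\fe)<r$ and the inequality $\geq$.

For the reverse inequality, it suffices by (2) to show that the ideal of minors of
$D$ of a given even size is generated by a principal minor. Choose an entry
$D_{\fl\fq}$ of least valuation; we may assume that it is non-zero. The Schur
complement $D'$ of $D[\fl\fq]$ is alternating, and its entries are divisible by
$D_{\fl\fq}$. The matrix $D$ is equivalent to $D[\fl\fq]\oplus D'$. The principal
minors of $D$ containing $\fl$ and $\fq$ are $D_{\fl\fq}^2$ times those of $D'$.
The claim follows by induction on the size of $D$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:str}}

Fix $i$, $\nu$, $h$ and $n$. The minimum in the definition of
$\partial^{(i)}(\nu)$ is non-decreasing in $m$. A sequence $d_j\in\cN_j$ with
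$\nu(d_j)\leq\nu$ and $k(d_j)\leq h$ defines a set $\fd$ with the same bounds, and
every such $\fd$ arises in this way. So the limit over $m$ equals
\[
\min\{\ord_p\delta_\fd(u_{i,n})-k(\fd)\mid\nu(\fd)\leq\nu,\ k(\fd)\leq h\}.
\]
By Proposition \ref{prop:rec} and Theorem \ref{thm:formula}, we obtain
$\partial^{(i)}(\nu)=\infty$ for $i<e$, and
\begin{equation}\label{eq:partial}
\partial^{(e)}(\nu)=C+\min\{\len\Sel(\fe)\mid\nu(\fe)\leq\nu\}.
\end{equation}
The minimum on the right is non-negative and non-increasing in $\nu$. So finitely
many sets $\fe$ attain it for all $\nu$. Take the set $\fd$ of \S\ref{sec:matrix}
large enough to contain them. Then \eqref{eq:Y} and Lemma \ref{lem:alt}(3) show
that $\partial^{(e)}(\nu)$ is finite exactly when $\nu\geq r$, and that
$\lambda_j=\lambda'_j$. Together with Lemma \ref{lem:Z}, this proves the theorem.
\qed

\subsection{Proof of Theorem \ref{thm:min}}

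Since $Z=0$, we have $M=\widetilde M$ and $Y_\fe=\Sel(\fe)^\vee$ in
\S\ref{sec:matrix}. By Lemma \ref{lem:alt}(1) and \eqref{eq:partial}, it follows
that $\partial(\infty)=C$.

Take $n>C+c_0+h$. Consider a sequence $d_j\in\cN_j$ with $\nu(d_j),k(d_j)\leq h$,
and let $\fe_0$ be the corresponding set. By Proposition \ref{prop:rec} and
Theorem \ref{thm:formula}, most $d_j$ are $\delta$-minimal if and only if $\fe_0$
is minimal among the sets $\fe$ with $\Sel(\fe)=0$. Such sets exist by Lemma
\ref{lem:alt}(1), which proves the last sentence of the theorem.

Let $\fe_0$ be such a minimal set, and apply Lemma \ref{lem:alt}(2) with a large
$\fd\supset\fe_0$. If an entry $D_{\fl\fq}$ were a unit, then
$\Sel(\fe_0\setminus\{\fl,\fq\})$ would vanish. So $D\equiv0\pmod p$, and
$\dim\Sel[p]=\nu(\fe_0)$. The kernel of
\begin{equation}\label{eq:loc}
\Sel[p]\longrightarrow\bigoplus_{\fl\in\fe_0}(W/(\tau_\fl-1)W)[p]
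\end{equation}
lies in $\Sel(\fe_0)=0$. Hence \eqref{eq:loc} is bijective.

Let $N_\fl:=(\tau_\fl-1)/p^{k_\fl}$. The summand at $\fl$ is $E[p]/N_\fl E[p]$.
For most $j$, the Kummer isomorphism
$E(\bF_{\ell_j})\otimes\bZ_p\cong T/(\Fr_{\ell_j}-1)T$ identifies
$\overline E_{\ell_j}$ with this quotient. Moreover, $\Sel(\bQ,E[p])\to\Sel[p]$ is
surjective with kernel $E(\bQ)_{\rm tors}/p$. So the sequence in the theorem is
exact for most $d_j$.

If the theorem failed for arbitrarily large $m$, we could choose every $d_j$ to be
a counterexample. This contradicts what we have just proved. \qed

\subsection{Proof of Theorem \ref{thm:const}}\label{sec:const}

Since $\partial(\infty)=C$, we have to compute $C$. Let $c_q$ be the Tamagawa
number at $q$, and put $w:=\len E(\bQ)[p^\infty]$ and
$w_q:=\len E(\bQ_q)[p^\infty]$. For $q\neq p$ we have $w_q=\ord_p(c_q\cE_q)$. The
formal group at $p$ has index $pc_p\cE_p$ in $E(\bQ_p)$, and $\log_\omega$ maps it
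isomorphically onto $p\bZ_p$. Local duality therefore gives
$\ord_p\exp^*H^1(\bQ_p,T)=\ord_p(c_p\cE_p)-w_p$. Hence
\begin{equation}\label{eq:C}
C=I(\kappa)+\ord_p(c_p)-w_p .
\end{equation}

Put $I_\fd(\alpha):=\ind(\kappa_\fd(\alpha))-k(\fd)-\len\cX_\fd(A_\alpha)$. Fix a
core vertex $\fd$ and a path of $\kappa$-edges from $1$ to $\fd$. For small
$\alpha\neq0$, the finitely many elements $f_\fl(\kappa_\fe)$ along the path do
not vanish at $\alpha$. So Lemma \ref{lem:edge} gives
$I_1(\alpha)=I_\fd(\alpha)$.

We claim that $I_\fd(\alpha)=I_\fd(0)=I(\kappa)$ for small $\alpha$. Consider the
twists $T_{A_\alpha}\otimes\bQ_p/\bZ_p$ and $\Hom(T_{A_\alpha},\mu_{p^\infty})$ of
$W$. For small $\alpha$, their invariants over $\bQ$ and over $\bQ_q$
$(q\mid Np)$ are the same finite groups as for $\alpha=0$. For a given $n$, the
$p^n$-torsion of the dual Selmer group, and the order of
$\kappa_\fd(\alpha)\otimes p^{-n}$ in the cohomology of
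$T_{A_\alpha}\otimes\bQ_p/\bZ_p$, therefore depend only on $\alpha$ modulo a large
power of $p$. As $\cX_\fd(A_0)$ is finite and $\kappa_\fd(0)\neq0$, taking $n$
large proves the claim.

It remains to compute $I_1(\alpha)$. For $q\mid N$ with $q\neq p$, local duality
shows that $H^2(\bQ_q,\bT)$ has characteristic ideal
$(1-a_qq^{-1}\sigma_q^{-1})$. The characteristic ideal of $H^2(G_S,\bT)$ is that
of $\mathbf H^2$ multiplied by these ideals. Since $p$ is odd, the complex
$\mathbf R\Gamma(G_S,\bT)$ is perfect. Specializing its determinant at a small
$\alpha\neq0$ gives
\[
\ord_p\Delta(\alpha)-\sum_{q\mid N,\,q\neq p}\ord_p\cE_q
=\ind(z(\alpha))+w-\len H^2(G_S,T_{A_\alpha}).
\]
Here $w$ is the length of the torsion subgroup of $H^1(G_S,T_{A_\alpha})$. By
Poitou--Tate duality,
\[
\len H^2(G_S,T_{A_\alpha})=\len\cX_1(A_\alpha)+\sum_{q\mid Np}w_q-w .
\]
Since $\kappa_1=z/t^e$, these two equalities give
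\[
I_1(\alpha)=\ord_p\Delta^*+\sum_{q\neq p}\ord_pc_q+w_p-2w .
\]
Substituting this in \eqref{eq:C} proves the theorem. \qed

\appendix

\section{Prime conductors and complex multiplication}\label{sec:app}

In this appendix $E$ and $p$ are arbitrary, and we prove Theorem \ref{thm:cm}. We
use \S\ref{sec:patch}, \S\ref{sec:kato} and the identities \eqref{eq:rec2} and
\eqref{eq:hecke}, all of which hold for every $E$.

Let $\cG$ be the set of $g\in G_S$ such that $g-1$ is invertible on $V$ and $g$
fixes all $p$-power roots of $1$ and of the primes dividing $Np$. A sequence
$q_j\in\cQ_j$ with $\ord_p\#E(\bF_{q_j})$ bounded defines an ultraprime $\fq$ with
$g_\fq\in\cG$. By the Chebotarev density theorem, every element of $\cG$ arises in
this way. Only such ultraprimes are used below. They satisfy $H^*(\bQ_\fq,V)=0$.

The set $\cG$ is not empty. Indeed, let $G^1:=G\cap\mathrm{SL}(T)$, and let
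$G^2\subset G^1$ be the image of the group fixing the above roots. Then $G^1/G^2$
is a subquotient of a finite sum of copies of $\bZ_p(1)$. A scalar $\lambda\in G$
acts on it both trivially and by $\lambda^2$, so it is finite. Thus $G^2$ is open
in $\mathrm{SL}(T)$ or in the normalizer of a norm one torus, and it has an
element without the eigenvalue $1$.

\subsection{Tame height pairings}

Put $U:=H^1(G_S,V)$, $U_0:=\ker(\loc_p|_U)$ and $s:=\dim U_0$. By duality and the
Euler characteristic formula, $\dim H^2(G_S,V)=s$ and $\dim U=s+1$. We have
$r=s+1$ if $\exp^*(U)=0$. Otherwise $r=s$, and $U_0$ is the kernel of $\exp^*$ on
$U$.

Choose cocycles representing $U$ linearly. For $x,y\in U$, the class
$x\cup y\in H^2(G_S,\bQ_p(1))$ has trivial local invariants away from $p$, so it
is zero. Choose cochains $w_{x,y}$, bilinear in $(x,y)$, whose coboundary is
$x\cup y$. For $g\in\cG$ put
\[
h_g(x,y):=\langle(g-1)^{-1}x(g),y(g)\rangle-w_{x,y}(g).
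\]
This is a cohomological version of the Mazur--Tate pairing of \cite{MT}.

\begin{lemma}\label{lem:height}
Fix $g\in\cG$. The forms $h_{g'}-h_g$ with $g'\in\cG$ include a lattice in the
space of symmetric forms on $U$.
\end{lemma}

\begin{proof}
Let $J$ be the kernel of $G_S\to G$. Since $H^1(G,V)=0$ and $V$ is absolutely
irreducible, the image of the evaluation map $J\to\Hom(U,V)$ spans the target. On
the closed commutator subgroup $J'$ of $J$, the cocycles representing $U$ vanish
and $w$ is a homomorphism. For $k\in J'$ we have $gk\in\cG$ and
$h_{gk}=h_g-w(k)$. The coboundary relation gives, for $a,b\in J$,
\[
w_{x,y}(aba^{-1}b^{-1})=-\langle x(a),y(b)\rangle-\langle y(a),x(b)\rangle .
\]
These forms are symmetric, and they span all symmetric forms. So $w(J')$ is the
required lattice.
\end{proof}

Let $\fd=\fq_1\cdots\fq_k$. Let $\chi_i$ be the additive character given by the
logarithms at $\fq_i$. We compute patched cohomology by taking ultraproducts of
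cochains modulo $p^m$, passing to the inverse limit, and inverting $p$.

\begin{lemma}\label{lem:bock}
There are non-zero multiples $h_i$ of the forms $h_{g_{\fq_i}}$ with the following
property. Let $x_1,\dots,x_k\in U$, and let $x'$ be a patched cochain with
coboundary $-\sum_i\chi_i\cup x_i$. Then $\loc_px'$ is a cocycle, and for every
$y\in U$ its Tate pairing with $\loc_py$ is $\sum_ih_i(x_i,y)$.
\end{lemma}

\begin{proof}
The cochain $x'\cup y-\sum_i\chi_i\cup w_{x_i,y}$ is a cocycle with values in
$\bQ_p(1)$, so its local invariants add up to zero. By the definition of $\cQ_j$,
the $\chi_i$ vanish on the decomposition groups at $S$. The total contribution of
$S$ is therefore the Tate pairing of $x'$ and $y$ at $p$.

At $\fq_i$, each $x_l$ is the coboundary of
$\beta_l:=(g_{\fq_i}-1)^{-1}x_l(g_{\fq_i})$. The cochain
$x'-\sum_l\chi_l\cup\beta_l$ is then a cocycle, and hence a coboundary. So the
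local class is that of $\sum_l\chi_l\cup(\beta_l\cup y-w_{x_l,y})$. The cocycles
in parentheses are unramified, and only $\chi_i$ ramifies at $\fq_i$. The
invariant is thus a fixed unit times $h_{g_{\fq_i}}(x_i,y)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:cm}}

Let $\fq_1=(q_j)_j$ be given, and put
\[
\theta(X):=\lim_j\sum_{a=1}^{q_j-1}[a/q_j](1+X)^{\log_{q_j}(a)}\in\bQ_p[[X]].
\]
Its order of vanishing is the least $i$ with $\lim_jM_i(q_j)\neq0$. We shall show
that this order is always at least $r$, that it exceeds $r$ if $e>0$, and that it
equals $r$ for some $\fq_1$ if $e=0$. This proves the first assertion, since a
sequence which does not tend to zero has a subsequence bounded away from zero. The
second assertion follows from it. Indeed, Burungale and Tian
\cite[Theorem 2.6]{BT25} proved Kato's main conjecture after inverting $p$ for CM
newforms and all $p$, so that $e=0$ for CM curves.

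\emph{Step 1: a matrix.} By Lemma \ref{lem:height}, we can choose
$\fq_2,\dots,\fq_k$ such that the span of the $h_i$ contains all symmetric forms.
Put $\mathcal R:=\bQ_p[[t,X_1,\dots,X_k]]$, where $1+X_i$ is the generator of the
Galois group at $\fq_i$. Form the patched cochain complexes of
$T\otimes\bZ_p[[t,X]]/(t,X)^n$, invert $p$, and take the limit over $n$. The terms
of the resulting complex are power series with coefficients in the patched complex
of $V$, and the differential deforms the one for $V$.

We have $H^*(\fd,V)=H^*(G_S,V)$. By the homological perturbation lemma, our
complex is therefore equivalent, compatibly with specialization, to
\[
\mathcal R^{s+1}\xrightarrow{\ B\ }\mathcal R^s
\]
in degrees one and two. Here $B(0)=0$, and the coefficient of $X_i$ in $B$ is, up
to sign, the cup product with $\chi_i$ on $U$. Let $\mathbf m\in\ker B$ be the
vector of signed maximal minors of $B$, with $\mathbf m=1$ if $s=0$.

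\emph{Step 2: the entries of $\mathbf m$ are coprime.} Choose a basis of $U$ whose
first $s$ vectors span $U_0$. Let $S_1$ be the identity matrix, and let $S_2$ have
entries $1$ next to the diagonal and $0$ elsewhere. The first $s$ rows of
$aS_1+bS_2$ have rank $s$ for all $(a,b)\neq(0,0)$ in $\overline\bQ_p^{\,2}$.

Write $aS_1+bS_2=\sum_ic_i(a,b)h_i$ with linear forms $c_i$. By Lemma
\ref{lem:bock} and extension of scalars, the kernel of the cup product with
$\sum_ic_i(a,b)\chi_i$ is orthogonal to $U_0$ under $aS_1+bS_2$. So this cup
product has rank $s$. Hence, after the substitution $t=0$, $X_i=c_i(a,b)$, the
parts of degree $s$ of the minors have no common zero except the origin. A common
non-unit factor of the minors would give such a zero through its leading form.

\emph{Step 3: the zeta element.} The classes $z_{d_j}$ define an element of
$\ker B$. Since $\mathcal R$ is factorial, Step 2 shows that it equals
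$\xi\mathbf m$ for some $\xi\in\mathcal R$. The Euler factors at the $\fq_i$ and
the element $\mu$ are units in $\mathcal R$. When all the $X_i$ are set to zero,
our complex computes $H^*(G_S,\bT)\otimes_\Lambda\bQ_p[[t]]$, and $\xi\mathbf m$
becomes a unit multiple of $z$. The greatest common divisor of the entries of
$\mathbf m$ then has valuation $\len\coker B=\len_{(t)}\cX_1(\Lambda)$. By
\eqref{eq:e}, we get $\ord_t\xi(t,0)=e$. So $\xi$ is a unit if and only if $e=0$.

\emph{Step 4: the order of vanishing.} Now set $t=X_2=\dots=X_k=0$ and $X=X_1$.
The prime $p$ splits completely in the extensions defining $\chi_1$. So
$\exp^*\circ\loc_p$ is a $\bQ_p[[X]]$-linear map
$\varphi\colon\ker B\to\bQ_p[[X]]$. It differs from the pairing
$\{\exp^*(\cdot),1\}$ of \S\ref{sec:rel} by a factor with augmentation
$\Tr\eta=-1$. By \eqref{eq:rec2} and \eqref{eq:hecke}, $\theta$ is therefore a
unit multiple of $\xi\varphi(\mathbf m)$.

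Write $\mathbf m=X^s\mathbf m'$ with $\mathbf m'\in\ker B$, and put
$x:=\mathbf m'(0)\in U$. If $r=s+1$, then $\exp^*(x)=0$. So in both cases
$\ord_X\varphi(\mathbf m)\geq r$. By Step 3, this proves the two lower bounds for
the order of $\theta$.

By Lemma \ref{lem:height}, we can choose $\fq_1$ such that $h_1$ is
non-degenerate on both $U$ and $U_0$. By Lemma \ref{lem:bock}, the cup product
with $\chi_1$ then has rank $s$, so $x\neq0$. The same lemma gives
$h_1(x,U_0)=0$, so $x\notin U_0$. If $r=s$, it follows that $\exp^*(x)\neq0$ and
$\ord_X\varphi(\mathbf m)=r$.

Let $r=s+1$, and suppose that $X^2$ divides $\varphi(\mathbf m')$. Modulo $X^2$,
the class $\mathbf m'$ is represented by $x-Xx'$, where $x'$ has coboundary
$-\chi_1\cup x$. Our assumption says that $\exp^*(\loc_px')=0$. The kernel of
$\exp^*$ is isotropic and contains $\loc_p(U)$. So Lemma \ref{lem:bock} gives
$h_1(x,U)=0$, a contradiction. Hence $\ord_X\varphi(\mathbf m)=r$ in this case as
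well. If $e=0$, we conclude that $\theta$ has order exactly $r$. \qed

\end{document}
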